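\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bt}{\bar\theta}

\title{Discrete Shock Profiles of Arbitrary Strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The existence of discrete shock profiles is established for extreme shocks of systems of conservation laws, with no restriction on their strength, under standard monotonicity conditions on the Hugoniot curve. The result covers every continuous, strictly entropy dissipative scheme that preserves a compact convex set of states. It holds at every rational shock speed, measured in cells per time step, and for semi-discrete schemes at every speed. In particular, it applies to all shocks of isentropic gas dynamics and the schemes of Godunov, Lax--Friedrichs and Rusanov. Profiles of Rusanov's scheme are also obtained for all shocks of the ideal gas with the energy equation, in Lagrangian coordinates. A profile is sought as a zero of a field tangent to pointwise convex constraints. The problem is truncated to bounded lattices and an artificial drift is added. Two relative entropy fluxes then control the tails and force the drift to vanish in the limit.
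\end{abstract}
\maketitle

\section{Introduction}

This paper deals with travelling waves of a conservative difference scheme
$$u^{n+1}_j=u^n_j-\lambda\big(F_j(u^n)-F_{j-1}(u^n)\big),\quad j,n\in\Z,\leqno(1)$$
which approximates a hyperbolic system $u_t+f(u)_x=0$, $u\in\R^d$. Here $\lambda=\Delta t/\Delta x$, and $F_j$ is the numerical flux between the cells $j$ and $j+1$. Let $(u_-,u_+,s)$ be a shock with left state $u_-$, right state $u_+$ and speed $s$. Suppose that $\lambda s=p/q$, where $p$ and $q\geq1$ are coprime integers. A \emph{discrete shock profile} is a solution of (1) of the form
$$u^n_j=U_{qj-pn},\qquad \lim_{k\to\pm\infty}U_k=u_\pm.\leqno(2)$$
Similarly, a \emph{semi-discrete profile} is a solution of
$$\dot u_j=F_{j-1}(u)-F_j(u),\qquad u_j(t)=W(j-st),\qquad W(\pm\infty)=u_\pm.\leqno(3)$$

Profiles are the form in which a scheme represents an isolated shock, and the question of their existence goes back to the computations of Lax \cite{Lax}. Jennings \cite{Jen} answered it for monotone schemes for scalar equations by means of the comparison principle, which is not available for systems. For systems, Majda and Ralston \cite{MR} treated smooth first order schemes and rational $\lambda s$, Michelson \cite{Mic} third order schemes, and Liu and Yu \cite{LY} Diophantine values of $\lambda s$. Semi-discrete profiles were constructed in \cite{BG,BGH}. All these theorems are perturbative and require $|u_+-u_-|$ to be small.

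For strong shocks the problem has, as far as we know, remained open; see Serre's survey \cite{Ser}. The exceptions are cases that reduce to a scalar equation or can be solved by hand, such as stationary shocks in Godunov's scheme \cite{BGS}. The stability theory of large profiles takes their existence as a hypothesis \cite{God,BGHR}. By contrast, strong viscous profiles, which solve an ordinary differential equation, have long been known \cite{Gil,Mock,Smo}.

We remove the smallness assumption for \emph{extreme} shocks, i.e., those of the slowest or the fastest family, under the conditions of Proposition \ref{hugoniot}. These conditions hold for all shocks of a polytropic gas. Theorems \ref{explicit} and \ref{semi} give solutions of (1), (2) and of (3) for every continuous scheme that preserves a compact convex set of states and strictly dissipates an entropy. No differentiability of $F$ is needed, and the stencil and the order of accuracy are arbitrary. For gas dynamics we obtain the following.
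\begin{itemize}
\item Every shock of an isentropic polytropic gas has discrete profiles for the Godunov, Lax--Friedrichs and Rusanov schemes, whenever $\lambda s$ is rational and the usual CFL condition holds on an invariant region containing $u_\pm$. It has semi-discrete profiles for the Godunov and Rusanov fluxes (Theorem \ref{isen}).
\item Every shock of the ideal gas with the energy equation, in Lagrangian coordinates, has profiles for a Rusanov flux. This holds for the semi-discrete scheme, for the implicit scheme whenever $\lambda s$ is rational, and for the explicit scheme when $\lambda|s|=1/q$ with $q$ large (Theorem \ref{full}).
\end{itemize}
We do not treat irrational $\lambda s$, shocks of intermediate families, or the remaining mesh ratios in the last case. We make no claim about stability, which can fail \cite{BGS}.

Our approach comes from the work of Kryszewski and Siemianowski \cite{KS} on elliptic systems in $\R^N$. They impose pointwise convex constraints, solve truncated problems by a topological argument which requires the nonlinearity only to be \emph{tangent} to the constraints, and remove the truncation by tail estimates. An invariant region of a scheme is a constraint of this k\textrm{ind}, and the residual of the profile equation is tangent to it.

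In \cite{KS} the tails are controlled because the constraints shrink at infinity. Our problem is translation invariant, so the transition from $u_-$ to $u_+$ may escape to an end of the truncated lattice. We hold it in place by a drift of unknown size, chosen so that tangency and entropy dissipation are preserved. The main point is then to show that the drift vanishes in the limit. The use of an unknown speed together with a normalization is borrowed from combustion theory \cite{BNS}. Our estimates are discrete relatives of the boundary entropy inequalities of Dubois and LeFloch \cite{DL}. The drift is eliminated by the relative entropy identity along Hugoniot curves used by DiPerna \cite{DiP} and by Leger and Vasseur \cite{LV}.

The notation and an abstract lattice problem are introduced below. The truncated problem is solved in Section 2. Section 3 contains the main result (Theorem \ref{main}) and its consequences for general schemes. In Section 4 we recall the theorem on zeros of tangent fields and verify the assumptions for gas dynamics.

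\subsection{Preliminaries}
The scalar product in $\R^d$ is $\la\cdot,\cdot\ra$. The tangent cone to a closed convex set $C$ at $u\in C$ is
$$T_C(u):=\overline{\textstyle\bigcup_{h>0}h^{-1}(C-u)}.$$
It is a convex cone containing $C-u$.

For $K\subset\R^d$, the set $K^\Z$ of sequences $U=(U_k)$ carries the topology of pointwise convergence. A state $v\in K$ is identified with the constant sequence. A map $\Phi$ from $K^\Z$ to sequences is \emph{local} if $\Phi_k(U)=\varphi(U_{k-m},\dots,U_{k+m})$ for some $m$ and some continuous $\varphi$. For a constant sequence we write $\Phi(v):=\varphi(v,\dots,v)$.

Given a sequence $b$, let $(\Sigma_nb)_k:=b_{k+1}+\dots+b_{k+n}$ for $n\geq0$ and $(\Sigma_nb)_k:=-(b_{k+n+1}+\dots+b_k)$ for $n<0$. Then
\begin{equation}\label{sum}
(\Sigma_nb)_k-(\Sigma_nb)_{k-1}=b_{k+n}-b_k,\qquad \Sigma_nb=nb\ \text{ if $b$ is constant}.
\end{equation}

\subsection{The problem and general assumptions}
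We need three assumptions. They concern the system, the shock and the discretization, and are illustrated in Sections 3 and 4.

\begin{assumption}\label{A1}
The set $K\subset\R^d$ is convex, and $f:K\to\R^d$ and $E,Q:K\to\R$ are continuous. The function $E$ is strictly convex, and at each $v\in K$ a subgradient $E'(v)$ is fixed.
\end{assumption}

In applications $E$ is an entropy and $Q$ its flux. We do not require $E'$ to be continuous, so that $K$ may contain the vacuum. Put
\begin{gather*}
E(u|v):=E(u)-E(v)-\la E'(v),u-v\ra,\qquad Q(u|v):=Q(u)-Q(v)-\la E'(v),f(u)-f(v)\ra,\\
J(u,v):=E(u)+E(v)-2E\big(\tfrac{u+v}2\big).
\end{gather*}
The function $J$ is continuous and symmetric. Since $E(u|v)=J(u,v)+2E(\frac{u+v}2|v)$,
\begin{equation}\label{J}
0<J(u,v)\leq E(u|v)\quad\text{for }u\neq v.
\end{equation}

\begin{assumption}\label{A2}
The states $u_\pm\in K$ are distinct and $f(u_+)-f(u_-)=s(u_+-u_-)$. There are $\sigma_0\in\R$ and $0<\delta<|u_+-u_-|$ such that $B:=\{v\in K\mid |v-u_-|\leq\delta\}$ is compact and:
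\begin{enumerate}
\item $Q(v|u_+)<\sigma_0E(v|u_+)$ for $v\in B$, and $Q(v|u_-)\geq\sigma_0E(v|u_-)$ for $v\in B$;
\item if $v\in K\setminus\{u_-,u_+\}$, $\sigma<\sigma_0$ and $f(v)-f(u_-)=\sigma(v-u_-)$, then $Q(v|u_+)<\sigma E(v|u_+)$.
\end{enumerate}
\end{assumption}

This describes a shock of the slowest family (see Proposition \ref{hugoniot}). The fastest family is reduced to it by the reflection $x\mapsto-x$.

\begin{assumption}\label{A3}
Local maps $\cF$, $\cG$, $\cD$ on $K^\Z$ are given, with values in $\R^d$, $\R$, $[0,\infty)$, respectively. With $\cR_k:=\cF_{k-1}-\cF_k$, they satisfy:
\begin{enumerate}
\item $\cF(v)=f(v)-sv$ and $\cG(v)=Q(v)-sE(v)$ for $v\in K$;
\item $\la E'(U_k),\cR_k(U)\ra+\cD_k(U)\leq\cG_{k-1}(U)-\cG_k(U)$ for $U\in K^\Z$ and $k\in\Z$;
\item if $\cD_k(U)=0$ for all $k$, then $U$ is constant.
\end{enumerate}
\end{assumption}

Condition (2) is an entropy inequality in the form used by Tadmor \cite{Tad}, written in the frame of the shock. We study the problem
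\begin{equation}\label{P}
\cR_k(U)=0,\quad U_k\in K\quad(k\in\Z),\qquad\lim_{k\to\pm\infty}U_k=u_\pm.
\end{equation}
Summation of (2) shows that every solution satisfies
\begin{equation}\label{total}
\sum_k\cD_k(U)\leq Q(u_-)-Q(u_+)-s\big(E(u_-)-E(u_+)\big).
\end{equation}

\section{Bounded lattice}

Assumptions \ref{A1}--\ref{A3} are in force. We first introduce the drift. For $\theta\in[-1,1]$ let $\theta^\pm:=\max\{\pm\theta,0\}$, $\bt:=1-|\theta|$ and
\begin{align*}
\cF^\theta_k&:=\bt\cF_k-\theta^+U_{k+1}+\theta^-U_k,\\
\cG^\theta_k&:=\bt\cG_k-\theta^+E(U_{k+1})+\theta^-E(U_k),\\
\cD^\theta_k&:=\bt\cD_k+\theta^+J(U_{k+1},U_k)+\theta^-J(U_{k-1},U_k),\\
\cR^\theta_k&:=\cF^\theta_{k-1}-\cF^\theta_k=\bt\cR_k+\theta^+(U_{k+1}-U_k)+\theta^-(U_{k-1}-U_k).
\end{align*}
By \eqref{J}, conditions (2) and (3) of Assumption \ref{A3} hold for these maps as well. The drift changes the speed of the frame: for $|\theta|<1$,
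\begin{equation}\label{speed}
\cF^\theta(v)=\bt\big(f(v)-\sigma(\theta)v\big),\qquad\sigma(\theta):=s+\theta/\bt.
\end{equation}
Suppressing the dependence on $\theta$, we define the entropy fluxes relative to $u_\pm$ by
$$\cH^\pm_k(U):=\cG^\theta_k(U)-\cG^\theta(u_\pm)-\la E'(u_\pm),\cF^\theta_k(U)-\cF^\theta(u_\pm)\ra.$$
For all $U\in K^\Z$ and $v\in K$ they satisfy
\begin{gather}
\la E'(U_k)-E'(u_\pm),\cR^\theta_k(U)\ra+\cD^\theta_k(U)\leq\cH^\pm_{k-1}(U)-\cH^\pm_k(U),\label{H}\\
\cH^\pm(v)=\bt\,Q(v|u_\pm)-(\bt s+\theta)E(v|u_\pm).\label{Hconst}
\end{gather}

\begin{assumption}\label{A4}
In addition, one of the following holds.
\begin{enumerate}
\item[(C)] $K$ is compact and $\cR$ is \emph{tangent} to $K$, i.e., $\cR_k(U)\in T_K(U_k)$ for all $U\in K^\Z$.
\item[(O)] $K$ is open and:
\begin{enumerate}
\item[(a)] for every compact $C\subset K$ and $A>0$ there is a compact $C'\subset K$ such that $U_0\in C'$ whenever $U_k\in C$ for all $k<0$ and $\sup_k\cD^\theta_k(U)\leq A$ for some $\theta\in[-1,1]$;
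\item[(b)] if $|\theta|<1$, $\sigma(\theta)<\sigma_0$, $\cF^\theta_k(U)=\cF^\theta(u_-)$ for all $k$, and $\cD_k(U)\to0$ as $k\to+\infty$, then $\{U_k\}_{k\geq0}$ is relatively compact in $K$.
\end{enumerate}
\end{enumerate}
\end{assumption}

Case (O) serves for systems without a bounded invariant region and is used only in Subsection \ref{energy}. In case (C) let $K_N:=K$ and $\kappa_N:=0$.

In case (O) we create tangency by a penalty. Choose compact convex sets $K_N$, $N\geq0$, with
$$B\cup\{u_+\}\subset K_0,\qquad K_{N-1}\subset\operatorname{int}K_N,\qquad\textstyle\bigcup_NK_N=K.$$
For $N\geq1$ take $L_N>0$ so large that $u_++\cR^\theta_k(U)/L_N\in K_N$ for all $U\in K_N^\Z$ and all $\theta$. Let $\kappa_N:K_N\to[0,\infty)$ be continuous, equal to $0$ on $K_{N-1}$ and to $L_N$ on $\partial K_N$.

The truncated problem is to find $U\in K_N^\Z$ and $\theta\in[-1,1]$ such that
\begin{equation}\label{PN}
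\begin{cases}
\cR^\theta_k(U)=\kappa_N(U_k)(U_k-u_+)&\text{for }|k|\leq N,\\
U_k=u_\pm&\text{for }\pm k>N,\\
\nu(U):=\sup_{k\leq0}|U_k-u_-|=\delta.
\end{cases}
\end{equation}
We begin with \emph{a priori} estimates. Fix $m\geq1$ such that $\cH^\pm_k$ depends only on $U_{k-m},\dots,U_{k+m}$ and $\theta$.

\begin{lemma}\label{apriori}
There is $A>0$ such that, for all $N\geq m$, every solution of \eqref{PN} satisfies
\begin{equation}\label{est}
\sum_{k\leq l}\cD^\theta_k(U)\leq-\cH^-_l(U)\quad(l\leq0),\qquad
\cH^+_l(U)\geq0\quad(l\geq-N),\qquad
\sum_{k\in\Z}\cD^\theta_k(U)\leq A.
\end{equation}
\end{lemma}

\begin{proof}
Consider \eqref{H} with the sign $-$. Its first term vanishes for $k<-N$, because $U_k=u_-$. It also vanishes for $-N\leq k\leq0$, because then $U_k\in B$ and so $\cR^\theta_k(U)=0$. Since $\cH^-_k(U)=0$ for $k<-N-m$, summation gives the first estimate.

With the sign $+$, the first term vanishes for $k>N$. For $|k|\leq N$ it equals
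$$\kappa_N(U_k)\la E'(U_k)-E'(u_+),U_k-u_+\ra\geq0.$$
Since $\cH^+_k(U)=0$ for $k>N+m$, we get $\sum_{k>l}\cD^\theta_k(U)\leq\cH^+_l(U)$ for $l\geq-N$.

Finally, the total dissipation is at most $\cH^+_{-m}(U)-\cH^-_{-m}(U)$. This is a fixed continuous function of $\theta$ and of $U_{-2m},\dots,U_0\in B$, so it is bounded.
\end{proof}

\begin{theorem}\label{trunc}
Problem \eqref{PN} has a solution for every $N\geq1$.
\end{theorem}

\begin{proof}
\textbf{Step I}: Let $\mathbf K:=K_N^{2N+1}\times[-1,1]$. We regard its elements as pairs $(U,\theta)$, with $U_k=u_\pm$ for $\pm k>N$. Let $r$ be the metric projection of $\R$ onto $[-1,1]$, and define a continuous field $X$ on $\mathbf K$ by
$$X_k:=\cR^\theta_k(U)-\kappa_N(U_k)(U_k-u_+)\quad(|k|\leq N),\qquad X_*:=r\big(\theta+\delta-\nu(U)\big)-\theta.$$
Clearly $X_*\in T_{[-1,1]}(\theta)$. In case (C), $X_k$ is a nonnegative combination of the vectors $\cR_k(U)$ and $U_{k\pm1}-U_k$, which lie in $T_K(U_k)$. In case (O), if $U_k\in\partial K_N$, then
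$$X_k=L_N\big(u_++\cR^\theta_k(U)/L_N-U_k\big)\in T_{K_N}(U_k),$$
and at interior points there is nothing to check. Thus $X$ is tangent to $\mathbf K$. By Proposition \ref{tangent} it has a zero $(U,\theta)$.

\textbf{Step II}: It remains to show that $\nu(U)=\delta$. If $\nu(U)<\delta$, then $X_*=0$ forces $\theta=1$. The equations become
$$\big(1+\kappa_N(U_k)\big)(U_k-u_+)=U_{k+1}-u_+.$$
Hence $U_k=u_+$ for $|k|\leq N$, and $\nu(U)>\delta$, a contradiction.

If $\nu(U)>\delta$, then $\theta=-1$ and $(1+\kappa_N(U_k))(U_k-u_+)=U_{k-1}-u_+$. If $U_{k-1}=u_-$, then $U_k$ lies on the segment $[u_-,u_+]$, where $\kappa_N$ vanishes, so $U_k=u_-$. By induction $\nu(U)=0$, again a contradiction.
\end{proof}

\section{The problem on $\Z$}

We first determine the constant states that are compatible with \eqref{est}.

\begin{lemma}\label{states}
Let $\theta\in[-1,1]$ and $v\in K$.

{\rm(i)} If $v\in B$ and $\cH^-(v)\leq0\leq\cH^+(v)$, then $v=u_-$. If moreover $|\theta|<1$, then $\sigma(\theta)<\sigma_0$.

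{\rm(ii)} If $|\theta|<1$, $\sigma(\theta)<\sigma_0$, $\cF^\theta(v)=\cF^\theta(u_-)$ and $\cH^-(v)<0\leq\cH^+(v)$, then $v=u_+$ and $\theta=0$.
\end{lemma}

\begin{proof}
(i) Let $b:=\bt(\sigma_0-s)-\theta$. By \eqref{Hconst},
$$\cH^\pm(v)=\bt\big(Q(v|u_\pm)-\sigma_0E(v|u_\pm)\big)+bE(v|u_\pm).$$
The inequality $\cH^+(v)\geq0$ gives $b>0$. Indeed, if $\bt>0$, then the first term is negative by Assumption \ref{A2} (1), and if $\bt=0$, then $b=\pm1$ and $E(v|u_+)>0$. Next, $0\geq\cH^-(v)\geq bE(v|u_-)$, so $v=u_-$. For $|\theta|<1$ we have $b=\bt(\sigma_0-\sigma(\theta))$.

(ii) Since $\cH^-(u_-)=0$, we have $v\neq u_-$. By \eqref{speed} and \eqref{Hconst},
$$f(v)-f(u_-)=\sigma(\theta)(v-u_-),\qquad Q(v|u_+)\geq\sigma(\theta)E(v|u_+).$$
Assumption \ref{A2} (2) yields $v=u_+$. Hence $\sigma(\theta)=s$, i.e., $\theta=0$.
\end{proof}

Suppose that $\sum_k\cD^\theta_k(U)<\infty$. If the shifts $U_{l_n+\cdot}$ converge in $K^\Z$ and $l_n\to\pm\infty$, then $\cD^\theta$ vanishes identically on the limit, which is therefore a constant $v$. We call $v$ an \emph{end state} of $U$ at $\pm\infty$. If $\{U_k\}_{\pm k\geq0}$ is relatively compact in $K$, then end states at $\pm\infty$ exist, and if there is only one, then $U_k$ converges to it.

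\begin{theorem}\label{main}
Under Assumptions \ref{A1}--\ref{A3} and \ref{A4}, problem \eqref{P} has a solution with $\nu(U)=\delta$. It has uncountably many solutions, no two of which differ by a shift.
\end{theorem}

\begin{proof}
Let $(U^N,\theta_N)$ solve \eqref{PN}, and choose $k_N\in[-N,0]$ with $|U^N_{k_N}-u_-|=\delta$. We pass to subsequences without changing the notation. In particular, $\theta_N\to\theta$.

\textbf{Step I}: We claim that $(k_N)$ is bounded. Otherwise we may assume that $k_N\to-\infty$ and $U^N_{k_N+\cdot}\to V\in B^\Z$, where $|V_0-u_-|=\delta$. By \eqref{est} and Fatou's lemma,
$$\sum_k\cD^\theta_k(V)\leq A,\qquad\sum_{k\leq l}\cD^\theta_k(V)\leq-\cH^-_l(V)\quad(l\in\Z),\qquad\cH^+_l(V)\geq0\quad(l\geq0).$$
An end state $v\in B$ of $V$ at $+\infty$ thus satisfies
$$\cH^-(v)\leq-\sum_k\cD^\theta_k(V)\leq0\leq\cH^+(v).$$
By Lemma \ref{states} (i), $v=u_-$. Hence $\cH^-(v)=0$ and $\cD^\theta(V)\equiv0$. Then $V$ is the constant $u_-$, a contradiction.

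\textbf{Step II}: For each fixed $k$, the states $U^N_k$ stay in a compact subset of $K$. This is clear for $k\leq0$ and in case (C). In case (O) it follows from (a) and \eqref{est} by induction on $k$. Hence $U^N\to U\in K^\Z$, and $\kappa_N(U^N_k)=0$ for fixed $k$ and large $N$. Therefore $\cR^\theta(U)=0$. By Step I, $\nu(U)=\delta$. The estimates \eqref{est} hold for $U$, the second one for all $l\in\Z$.

Every end state at $-\infty$ satisfies the hypotheses of Lemma \ref{states} (i), so $U_k\to u_-$ as $k\to-\infty$. In particular $U$ is not constant. For $|\theta|=1$ the equation $\cR^\theta(U)=0$ has only constant solutions. Thus $|\theta|<1$, and the same lemma gives $\sigma(\theta)<\sigma_0$.

\textbf{Step III}: Since $\cR^\theta(U)=0$, we have $\cF^\theta_k(U)=\cF^\theta(u_-)$ for all $k$. Summing \eqref{H} from $-\infty$ and recalling Step II, we get
\begin{equation}\label{est2}
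\sum_{k\leq l}\cD^\theta_k(U)\leq-\cH^-_l(U),\qquad\cH^+_l(U)\geq0\qquad\text{for all }l\in\Z.
\end{equation}
The total dissipation is finite, and it is positive because $U$ is not constant. The set $\{U_k\}_{k\geq0}$ is relatively compact in $K$; in case (O) this follows from (b). Every end state $v$ at $+\infty$ satisfies $\cF^\theta(v)=\cF^\theta(u_-)$ and $\cH^-(v)<0\leq\cH^+(v)$. By Lemma \ref{states} (ii), $v=u_+$ and $\theta=0$. So $U$ solves \eqref{P}.

The assumptions remain valid when $\delta$ is decreased, so every number in $(0,\delta]$ is the value of $\nu$ on some solution. The shifts of one solution give only countably many values. This proves the last assertion.
\end{proof}

We now return to the scheme (1). Let $F$ be local with $F(v)=f(v)$, and put $H_j(u):=u_j-\lambda(F_j(u)-F_{j-1}(u))$.

\begin{definition}\label{diss}
Let $K$ be compact. The scheme (1) is \emph{dissipative} on $K$ if $H(K^\Z)\subset K^\Z$ and there is a local map $G$, with $G(v)=Q(v)$, such that
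$$D_j(u):=E(u_j)-\lambda\big(G_j(u)-G_{j-1}(u)\big)-E(H_j(u))\geq0$$
for all $u\in K^\Z$, and $D(u)\equiv0$ only for constant $u$.
\end{definition}

For a local map $\Phi$ we write $\hat\Phi_k(U):=\Phi_0\big((U_{k+qi})_{i\in\Z}\big)$.

\begin{theorem}\label{explicit}
Let Assumptions \ref{A1} and \ref{A2} hold with $K$ compact. If the scheme {\rm(1)} is dissipative on $K$ and $\lambda s$ is rational, then it has uncountably many discrete shock profiles {\rm(2)} with values in $K$, no two of which differ by a shift.
\end{theorem}

\begin{proof}
The sequence $u^n_j=U_{qj-pn}$ solves (1) if and only if $U_k=\hat H_{k+p}(U)$ for all $k$. Define
\begin{gather*}
\cF_k:=\frac1q(\Sigma_q\hat F)_{k+p-q}-\frac1{q\lambda}(\Sigma_pU)_k,\qquad
\cG_k:=\frac1q(\Sigma_q\hat G)_{k+p-q}-\frac1{q\lambda}(\Sigma_pE(U))_k,\\
\cD_k:=\frac1{q\lambda}\Big(\hat D_{k+p}+J(\hat H_{k+p},U_k)\Big).
\end{gather*}
By \eqref{sum}, condition (1) of Assumption \ref{A3} holds and
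$$q\lambda\cR_k=\hat H_{k+p}-U_k,\qquad q\lambda(\cG_{k-1}-\cG_k)=E(\hat H_{k+p})-E(U_k)+\hat D_{k+p}.$$
The first identity gives the tangency (C). Both identities and \eqref{J} give condition (2).

If $\cD(U)\equiv0$, then $\hat D(U)\equiv0$, so $U$ has period $q$. Consequently $\hat H_{k+p}=U_{k+p}$, and the term with $J$ gives $U_{k+p}=U_k$. As $p$ and $q$ are coprime, $U$ is constant. Theorem \ref{main} applies.
\end{proof}

\begin{theorem}\label{semi}
Let Assumptions \ref{A1} and \ref{A2} hold with $K$ compact, and let {\rm(1)} be dissipative on $K$ for some $\lambda=\lambda_0$. Then {\rm(3)} has a solution, whatever the speed $s$.
\end{theorem}

\begin{proof}
For $s=0$, $W$ is needed only on $\Z$, and Theorem \ref{explicit} provides it. Let $s\neq0$, and let $D$ be the dissipation for $\lambda_0$. For $\lambda\leq\lambda_0$ the new value $H_j$ is a convex combination of $u_j$ and of the value for $\lambda_0$. So the scheme remains dissipative, with the same $G$ and with dissipation at least $(\lambda/\lambda_0)D$.

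For large $q$ take $\lambda=1/(q|s|)$, so that $p=\pm1$. Let $U^q$ be a profile with $\nu(U^q)=\delta$, shifted so that also $|U^q_0-u_-|=\delta$. It satisfies \eqref{est2} with $\theta=0$, and $\cD_k\geq\hat D_{k+p}/(q\lambda_0)$. The equation gives $|U^q_{k+1}-U^q_k|\leq c/q$, with $c$ independent of $q$. Hence the piecewise linear functions with values $U^q_k$ at $k/q$ converge locally uniformly, along a subsequence, to a Lipschitz function $W$. We have $W(x)\in B$ for $x\leq0$, and $|W(0)-u_-|=\delta$.

For a local map $\Phi$ write $\Phi[W](y):=\Phi_0\big((W(y+i))_{i\in\Z}\big)$. The sums in $\cF$ and $\cG$ are Riemann sums. The identity $\cF_k(U^q)=\cF(u_-)$ therefore becomes
\begin{equation}\label{integral}
\int_{x-1}^xF[W](y)\,dy-sW(x)=f(u_-)-su_-.
\end{equation}
Thus $W\in C^1$, and differentiation gives the equation in (3). In the same way $\cH^\pm_{\lfloor qx\rfloor}(U^q)$ converges to a bounded function $h^\pm(x)$. It is given by the definition of $\cH^\pm$, with the left-hand side of \eqref{integral} in place of $\cF_k$ and $\int_{x-1}^xG[W]-sE(W(x))$ in place of $\cG_k$. By \eqref{est2},
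$$\frac1{\lambda_0}\int_{-\infty}^xD[W](y)\,dy\leq-h^-(x),\qquad h^+(x)\geq0.$$

A solution of \eqref{integral} with $D[W]\equiv0$ has period $1$, and is then constant, since $s\neq0$. As $D[W]$ is integrable, every limit of translates $W(x_n+\cdot)$ with $|x_n|\to\infty$ is a constant $v$ with $\cF(v)=\cF(u_-)$. Lemma \ref{states} (i), with $\theta=0$, gives $W(-\infty)=u_-$ and $s<\sigma_0$. So $W$ is not constant and $\int_\R D[W]>0$. Lemma \ref{states} (ii) now gives $W(+\infty)=u_+$.
\end{proof}

\section{Tangent fields, extreme shocks and gas dynamics}

\subsection{Zeros of tangent fields}
The following fact is due to Browder \cite{Bro}. It is the finite dimensional case of the existence principle furnished by the constrained degree of \cite{KS}.

\begin{proposition}\label{tangent}
Let $\mathbf K\subset\R^n$ be nonempty, compact and convex. A continuous field $X$ on $\mathbf K$ with $X(z)\in T_{\mathbf K}(z)$ for all $z\in\mathbf K$ has a zero.
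\end{proposition}

\begin{proof}
Let $r$ be the metric projection onto $\mathbf K$. By Brouwer's theorem, $z=r(z+X(z))$ for some $z\in\mathbf K$. Then $\la X(z),\xi\ra\leq0$ for all $\xi\in\mathbf K-z$, and so for all $\xi\in T_{\mathbf K}(z)$. Take $\xi=X(z)$.
\end{proof}

\subsection{Extreme shocks}
Let Assumption \ref{A1} hold with $K$ compact or open. Suppose that $f,E,Q$ are also defined and smooth on an open set $O\ni u_-$, on which $E'$ is the gradient, $E''>0$ and $Q'=E'f'$. Let $\mu$ be the smallest eigenvalue of $f'(u_-)$. The hypotheses and the computation below are essentially those of \cite{LV}.

\begin{proposition}\label{hugoniot}
Let $(S(t),\varsigma(t))$, $0\leq t<T$, be a $C^1$ curve in $O\times\R$ which starts at $(u_-,\mu)$ and satisfies $f(S)-f(u_-)=\varsigma(S-u_-)$. Suppose that:
\begin{enumerate}
\item[\rm(i)] $\varsigma(t)$ is strictly decreasing and $E(u_-|S(t))$ is strictly increasing;
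\item[\rm(ii)] every $v\in K$ with $f(v)-f(u_-)=\sigma(v-u_-)$ for some $\sigma<\mu$ lies on the curve $S$.
\end{enumerate}
If $t_0>0$ and $u_+:=S(t_0)\in K$, then Assumption \ref{A2} holds with $s=\varsigma(t_0)$ and some $\sigma_0<\mu$.
\end{proposition}

\begin{proof}
Let $\psi(t):=Q(S|u_+)-\varsigma E(S|u_+)$. Differentiating the jump relation gives $(f'(S)-\varsigma)S'=\varsigma'(S-u_-)$. Hence
$$\psi'=\varsigma'\Big(\la E'(S)-E'(u_+),S-u_-\ra-E(S|u_+)\Big)=\varsigma'\big(E(u_-|S)-E(u_-|u_+)\big).$$
Since $\psi(t_0)=0$, (i) yields $\psi(t)<0$ for $t\neq t_0$. Together with (ii), this proves condition (2) for every $\sigma_0<\mu$.

The inequality $\psi(0)<0$ allows us to choose $\sigma_0<\mu$ with $Q(u_-|u_+)<\sigma_0E(u_-|u_+)$. The function $Q(\cdot|u_-)-\sigma_0E(\cdot|u_-)$ and its gradient vanish at $u_-$. Its Hessian there is the positive definite symmetric matrix $E''(u_-)(f'(u_-)-\sigma_0)$. So condition (1) holds for small $\delta$.
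\end{proof}

\subsection{Isentropic gas dynamics}
Let $\gamma>1$, $u=(\rho,\rho w)$, $P=\rho^\gamma$, $\mathsf c=\sqrt{\gamma\rho^{\gamma-1}}$ and
$$f=(\rho w,\ \rho w^2+P),\qquad E=\tfrac12\rho w^2+\tfrac P{\gamma-1},\qquad Q=w(E+P).$$
For $\gamma=2$ these are the shallow water equations. Given $z_1<z_2$, let
$$K:=\{0\}\cup\Big\{u\ \Big|\ \rho>0,\ \ w-\tfrac{2\mathsf c}{\gamma-1}\geq z_1,\ \ w+\tfrac{2\mathsf c}{\gamma-1}\leq z_2\Big\},\qquad\Lambda:=\sup_{K\setminus\{0\}}(|w|+\mathsf c).$$
Any two states lie in such a set. It is compact and convex, and Assumption \ref{A1} holds with $E'(0):=0$.

We use the following classical facts (see \cite{Smo,Hoff,CW}). For $u,v\in K$ the Riemann problem has a self-similar entropy solution $\omega(x/t;u,v)$, made of shocks, rarefactions and possibly a vacuum. It takes values in $K$, its wave speeds lie in $[-\Lambda,\Lambda]$, and it depends continuously on $(u,v)$ in $L^1_{\rm loc}$. Its entropy production
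$$\Pi(u,v):=Q(u)-Q(v)+\int_{-\Lambda}^0\big(E(u)-E(\omega)\big)d\xi+\int_0^\Lambda\big(E(v)-E(\omega)\big)d\xi$$
is nonnegative. It vanishes only if $\omega$ has no shock, and then $\omega$ is continuous.

\emph{Godunov's} and \emph{Rusanov's} schemes have $F_j(u)=F(u_j,u_{j+1})$, where, respectively,
\begin{align}
F(u,v)&=f(u)+\int_{-\Lambda}^0\big(u-\omega(\xi;u,v)\big)d\xi=f(\omega(0\pm;u,v)),\notag\\
F(u,v)&=\tfrac12\big(f(u)+f(v)\big)-\tfrac12a(u,v)(v-u).\label{rus}
\end{align}
Here $a>0$ is continuous and bounds the moduli of the wave speeds of $\omega(\cdot;u,v)$. The \emph{Lax--Friedrichs} scheme is given by \eqref{rus} with $a=1/\lambda$.

\begin{theorem}\label{isen}
Let $(u_-,u_+,s)$ be any admissible shock of the isentropic gas, let $u_\pm\in K$, and let $\lambda s$ be rational. Then there are discrete shock profiles with values in $K$ for Godunov's scheme if $\lambda\Lambda\leq\frac12$, for Rusanov's scheme if $\lambda\max a\leq\frac12$, and for the Lax--Friedrichs scheme if $\lambda\Lambda\leq1$. For every $s$, the Godunov and Rusanov fluxes have semi-discrete profiles.
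\end{theorem}

\begin{proof}
\textbf{Step I}: By the reflection $(x,w)\mapsto(-x,-w)$ we may assume that the shock belongs to the first family. Here $O=\{\rho>0\}$ and $\mu=w_--\mathsf c_-$. Let $\tau=1/\rho$. Suppose that a state $v\neq u_-$ satisfies the jump relations with speed $\sigma<\mu$. The mass flux $\mathsf j:=\rho_-(w_--\sigma)$ exceeds $\rho_-\mathsf c_-$, so $v$ is not the vacuum, and
$$\mathsf j^2=\frac{P-P_-}{\tau_--\tau},\qquad w=w_--\mathsf j(\tau_--\tau),\qquad\sigma=w_--\mathsf j\tau_-.$$
Since $P$ is strictly convex in $\tau$, we have $\tau<\tau_-$. These formulas define a smooth curve, parametrized by $\rho\geq\rho_-$, along which $\mathsf j$ increases and $\sigma$ decreases. With $\iota(\rho):=\rho^\gamma/(\gamma-1)$,
$$E(u_-|v)=\tfrac12\rho_-(P-P_-)(\tau_--\tau)+\big(\iota(\rho_-)-\iota(\rho)-\iota'(\rho)(\rho_--\rho)\big).$$
Both terms increase with $\rho$. So Proposition \ref{hugoniot} gives Assumption \ref{A2}.

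\textbf{Step II}: We check Definition \ref{diss} by the standard averaging arguments (cf.\ \cite{HLL,Hoff}). For Godunov's scheme let $G(u,v):=Q(u)+\int_{-\Lambda}^0(E(u)-E(\omega))d\xi$. Let $\tilde u$ be the juxtaposition of the Riemann solutions at time $\lambda$, with cells of unit length. Then $H_j(u)$ is the mean of $\tilde u$ over the cell $j$, so it lies in $K$, and
$$D_j(u)=\Big(\int_{j-1/2}^{j+1/2}E(\tilde u)\,dx-E(H_j(u))\Big)+\lambda\Pi(u_{j-1},u_j).$$
Both terms are nonnegative. If $D\equiv0$, then $\tilde u$ is continuous and constant on each cell. Since $\tilde u(j)=u_j$, the sequence $u$ is constant.

For Rusanov's scheme let
\begin{gather}
G(u,v):=\tfrac12\big(Q(u)+Q(v)\big)-\tfrac12a\big(E(v)-E(u)\big),\label{rusG}\\
\bar u:=\frac{u+v}2-\frac{f(v)-f(u)}{2a},\qquad\bar E:=\frac{E(u)+E(v)}2-\frac{Q(v)-Q(u)}{2a}.\notag
\end{gather}
Then $\bar u$ is the mean of $\omega$ over $(-a,a)$, and $\bar E$ is the mean of $E(\omega)$ plus $\Pi/(2a)$. Therefore
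\begin{equation}\label{bar}
\bar u\in K,\qquad\bar E\geq E(\bar u),\quad\text{with equality only if }u=v.
\end{equation}
Let the indices $r$ and $l$ refer to the pairs $(u_j,u_{j+1})$ and $(u_{j-1},u_j)$. Then
$$H_j=(1-\lambda a_r-\lambda a_l)u_j+\lambda a_r\bar u_r+\lambda a_l\bar u_l,$$
and $E(u_j)-\lambda(G_j-G_{j-1})$ is the same convex combination of $E(u_j)$, $\bar E_r$, $\bar E_l$. By \eqref{bar} the scheme is dissipative. Theorems \ref{explicit} and \ref{semi} apply to both schemes.

\textbf{Step III}: The Lax--Friedrichs scheme does not dissipate sequences of period $2$, so we use Theorem \ref{main} directly. With $a=1/\lambda$, the profile equation is $U_k=\bar u(U_{k+p-q},U_{k+p+q})$. Let $\ell:=\gcd(q-p,q+p)$, $n_1:=(q-p)/\ell$ and $n_2:=(q+p)/\ell$. It suffices to solve
$$V_k=\bar u_k:=\bar u(V_{k-n_1},V_{k+n_2}),\qquad\lim_{k\to\pm\infty}V_k=u_\pm,$$
and to put $U_k:=V_{\lfloor k/\ell\rfloor}$.

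We have $\bar u(u,v)=M^+(u)+M^-(v)$, where $M^\pm(v):=\frac12(v\pm\lambda f(v))$. Let $\bar E_k:=\bar E(V_{k-n_1},V_{k+n_2})$ and
$$\cF:=-\frac\ell{q\lambda}\Big(\Sigma_{-n_1}M^+(V)+\Sigma_{n_2}M^-(V)\Big),\qquad\cD_k:=\frac\ell{q\lambda}\Big(\bar E_k-E(\bar u_k)+J(\bar u_k,V_k)\Big).$$
Define $\cG$ like $\cF$, with $\frac12(E\pm\lambda Q)$ in place of $M^\pm$. By \eqref{sum}, condition (1) of Assumption \ref{A3} holds and
$$\cR_k=\frac\ell{q\lambda}(\bar u_k-V_k),\qquad\cG_{k-1}-\cG_k=\frac\ell{q\lambda}\big(\bar E_k-E(V_k)\big).$$
So \eqref{J} and \eqref{bar} give condition (2) and the tangency (C). If $\cD(V)\equiv0$, then $V_{k-n_1}=V_{k+n_2}=V_k$ for all $k$. As $n_1$ and $n_2$ are coprime, $V$ is constant.
\end{proof}

\subsection{Gas dynamics with the energy equation}\label{energy}
This system has no useful bounded invariant region, and we use case (O). In Lagrangian coordinates $u=(\tau,w,e+w^2/2)$, $P=(\gamma-1)e/\tau$ with $\gamma>1$, and
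$$f=(-w,P,Pw),\qquad E=-\log e-(\gamma-1)\log\tau,\qquad Q=0,\qquad K=\{\tau>0,\ e>0\}.$$
We take the fluxes \eqref{rus} and \eqref{rusG} with
\begin{equation}\label{a}
a(u,v):=\alpha\Lambda(u,v)+a_0,\qquad\Lambda(u,v):=\frac{\sqrt{\gamma(\gamma-1)\max\{e_u,e_v\}}}{\min\{\tau_u,\tau_v\}},
\end{equation}
where $\alpha>1$ and $a_0>0$ are arbitrary. Note that $\Lambda(u,u)$ is the sound speed, so $\mu=-\Lambda(u_-,u_-)$. The \emph{implicit} scheme is (1) with $F(u^{n+1})$ in place of $F(u^n)$. Below, $c$ denotes positive constants independent of $q$ and $\lambda$.

For $u,v\in K$ put
$$x:=\frac{e_v}{e_u},\qquad y:=\frac{\tau_v}{\tau_u},\qquad\zeta:=\frac{w_v-w_u}{\sqrt{e_u}},\qquad\varpi:=\frac{P_v-P_u}{\sqrt{e_u}}.$$
With $\phi(t):=t-1-\log t$, direct calculation gives
\begin{equation}\label{rel}
\begin{gathered}
E(v|u)=\phi(x)+(\gamma-1)\phi(y)+\tfrac12\zeta^2,\qquad Q(v|u)=\varpi\zeta,\\
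J(u,v)=\log\frac{(1+x+\zeta^2/4)^2}{4x}+(\gamma-1)\log\frac{(1+y)^2}{4y}.
\end{gathered}
\end{equation}
We measure a vector $z\in\R^3$ at a state $u$ by
$$\|z\|_u:=\frac{|z_1|}\tau+\frac{|z_2|}{\sqrt e}+\frac{|z_3-wz_2|}e,\qquad\text{so that}\quad\|v-u\|_u=|y-1|+|\zeta|+\big|x-1+\tfrac12\zeta^2\big|.$$
With $g:=\tau+\sqrt e$ and $M:=1+\tau+P$ we have
\begin{equation}\label{conv}
|z_1|+|z_2|\leq g\|z\|_u,\qquad|z_3|\leq(|w|+\sqrt e)\,g\|z\|_u,\qquad g+g\,a(u,u)\leq cM.
\end{equation}

\begin{lemma}\label{gas}
Let $u,v\in K$ and $E=E(v|u)$. Then:
\begin{enumerate}
\item[\rm(i)] $|Q(v|u)|\leq\Lambda(u,v)E$;
\item[\rm(ii)] $\|v-u\|_u+\|f(v)-f(u)\|_u/a(u,v)\leq c(\sqrt E+E)$, and $|\sqrt{e_v}-\sqrt{e_u}|\leq2\sqrt{e_u}\,\|v-u\|_u$;
\item[\rm(iii)] if $E\leq1$, then $a(u,u)$, $a(u,v)$, $a(v,v)$ are uniformly comparable, and so are $\|\cdot\|_u$, $\|\cdot\|_v$;
\item[\rm(iv)] if $\|z\|_u\leq\frac14$, then $u+z\in K$ and $E(u+z|u)\leq c\|z\|_u^2$.
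\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Phi:=\phi(x)+(\gamma-1)\phi(y)$. From $\phi(t)\geq(t-1)^2/(2\max\{1,t\})$ and the Cauchy--Schwarz inequality,
$$|x-y|^2\leq\tfrac{2\gamma}{\gamma-1}\max\{1,x,y\}\,\Phi.$$
As $\varpi=(\gamma-1)\sqrt{e_u}\,(x-y)/\tau_v$, this gives $|\varpi|\leq\Lambda(u,v)\sqrt{2\Phi}$. Now (i) follows from $\sqrt{2\Phi}\,|\zeta|\leq E$.

For (ii) we use $|t-1|\leq c(\sqrt{\phi(t)}+\phi(t))$, the inequality $|\sqrt x-1|\leq\min\{|x-1|,|x-1|^{1/2}\}$, and
$$\|f(v)-f(u)\|_u\leq\gamma|\zeta|\sqrt{e_u}/\tau_u+|\varpi|+|\varpi\zeta|.$$
In (iii) the numbers $x^{\pm1}$, $y^{\pm1}$, $\zeta$ are bounded. In (iv), the state $v=u+z$ has $|x-1|,|y-1|,|\zeta|\leq2\|z\|_u$.
\end{proof}

The Hugoniot curve of the first family is parametrized by $t=P/P_-\geq1$. With $\varkappa=\frac{\gamma-1}{\gamma+1}$ it is given by
$$\frac{\tau_-}\tau=\frac{t+\varkappa}{1+\varkappa t},\qquad\varsigma=-\Big(\frac{P_-}{\tau_-}\,\frac{t+\varkappa}{1-\varkappa}\Big)^{1/2},\qquad w=w_--\varsigma(\tau-\tau_-).$$
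The speed decreases from $\mu$ to $-\infty$, while $\tau_-/\tau$ and $e/e_-=t(1+\varkappa t)/(t+\varkappa)$ increase from $1$. Hence
$$E(u_-|S)=\phi(e_-/e)+(\gamma-1)\phi(\tau_-/\tau)+\tfrac{\gamma-1}2(1-1/t)(\tau_-/\tau-1)$$
is strictly increasing. For a given $\sigma<\mu$, the first two jump relations make $w$ and $P$ affine functions of $\tau$. The third, with $e=P\tau/(\gamma-1)$, is then a quadratic equation with leading coefficient $\sigma^3(\frac12+\frac1{\gamma-1})\neq0$. So the relations have exactly two real solutions $(\tau,w,P)$, namely $u_-$ and a point of the curve. By Proposition \ref{hugoniot}, every shock of the first family satisfies Assumption \ref{A2}, with $\sigma_0<\mu<0$.

\begin{lemma}\label{approx}
Let $\sigma<\mu$, $u_n\in K$, $P_n^*>0$ and
$$z^n:=(-w_n,P_n^*,P_n^*w_n)-\sigma u_n-f(u_-)+\sigma u_-.$$
If $|z_1^n|+|z_2^n|=o(1+\tau_n+P_n^*)$, then $\tau_n$, $w_n$, $P_n^*$ are bounded. If moreover $z_3^n\to0$ and $P_n^*\tau_n-(\gamma-1)e_n\to0$, then $\{u_n\}$ is relatively compact in $K$.
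\end{lemma}

\begin{proof}
We have $z_2^n-\sigma z_1^n=P_n^*+\sigma^2\tau_n+\text{const}$. This bounds $P_n^*$ and $\tau_n$, and then $z_1^n$ bounds $w_n$. Under the additional hypotheses, every cluster point of $(\tau_n,w_n,P_n^*)$ solves the jump relations. Both solutions have $\tau,P>0$.
\end{proof}

\begin{theorem}\label{full}
Let $(u_-,u_+,s)$ be any admissible shock of the ideal gas, and let $F$ be given by \eqref{rus}, \eqref{a}. Then:
\begin{enumerate}
\item[\rm(i)] the implicit scheme has discrete shock profiles for every $\lambda>0$ such that $\lambda s$ is rational;
\item[\rm(ii)] the explicit scheme has discrete shock profiles for $\lambda=1/(q|s|)$ and all large integers $q$;
\item[\rm(iii)] there is a semi-discrete profile.
\end{enumerate}
\end{theorem}

\begin{proof}
By reflection we may assume that the shock belongs to the first family, so that $s<\mu$.

\textbf{Step I}: We introduce a scheme which is explicit where the time step permits and implicit elsewhere. For $U\in K^\Z$ let $Y_k:=\hat F_{k-q}-\hat F_k$, $a_k:=a(U_k,U_k)$, $a_k^\pm:=a(U_k,U_{k\pm q})$, $E_k^\pm:=E(U_{k\pm q}|U_k)$ and
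$$\hat D_k:=\sum_\pm a_k^\pm E_k^\pm,\qquad r_k:=\sum_\pm a_k^\pm\Big(\sqrt{E_k^\pm}+E_k^\pm\Big),\qquad n_k:=\sum_\pm a_k^\pm(1+E_k^\pm).$$
We have
$$2Y_k=\sum_\pm\Big(a_k^\pm(U_{k\pm q}-U_k)\mp\big(f(U_{k\pm q})-f(U_k)\big)\Big),$$
and the same formula with $(E,Q)$ in place of $(u,f)$ holds for $2(\hat G_{k-q}-\hat G_k)$. With $\beta:=(1-1/\alpha)/4$, Lemma \ref{gas} gives
\begin{gather}
\la E'(U_k),Y_k\ra\leq\hat G_{k-q}-\hat G_k-2\beta\hat D_k,\label{semient}\\
\|Y_k\|_{U_k}+\|\hat F_k-f(U_k)\|_{U_k}\leq cr_k,\qquad r_k\leq c\big(\eta a_k+\hat D_k/\eta\big)\quad(0<\eta\leq1).\label{r}
\end{gather}
For the last inequality, treat the terms with $E_k^\pm\leq1$ and $E_k^\pm>1$ separately.

Let $V_k:=U_k+h_kY_k$, where either $h_k:=0$ for all $k$, or
\begin{equation}\label{h}
h_k:=\min\{\lambda,c_1/n_k\}\quad\text{for all }k.
\end{equation}
We have $r_k\leq2n_k$ and $r_k^2\leq2n_k\hat D_k$. By Lemma \ref{gas} (iv), there is therefore $c_1>0$, independent of $q$ and $\lambda$, for which
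\begin{equation}\label{V}
V_k\in K,\qquad E(V_k|U_k)\leq\beta\lambda\hat D_k.
\end{equation}
Define
\begin{gather*}
\cF_k:=\frac1q(\Sigma_q\hat F)_{k-q}-\frac1{q\lambda}(\Sigma_pV)_k,\qquad\cG_k:=\frac1q(\Sigma_q\hat G)_{k-q}-\frac1{q\lambda}(\Sigma_pE(V))_k,\\
\cD_k:=\frac1{q\lambda}E(V_{k+p}|U_k)+\frac\beta q\hat D_k.
\end{gather*}
Then
$$q\lambda\cR_k=V_{k+p}-V_k+\lambda Y_k=V_{k+p}-U_k+(\lambda-h_k)Y_k.$$
So $\cR(U)=0$ is the profile equation of the implicit scheme if all $h_k=0$, and of the explicit scheme if all $h_k=\lambda$. Condition (1) of Assumption \ref{A3} is clear. Condition (2) follows from \eqref{semient}, \eqref{V} and
$$\la E'(U_k),V_{k+p}-V_k\ra=E(V_{k+p})-E(V_k)-E(V_{k+p}|U_k)+E(V_k|U_k).$$
If $\cD(U)\equiv0$, then $U$ has period $q$, so $V=U$, and then $U$ has period $p$. This proves condition (3).

\textbf{Step II}: We verify (O), for fixed $p$, $q$ and either choice of $h_k$. A bound on $\sup_k\cD^\theta_k$ bounds $J(U_{-q},U_0)$ if $|\theta|\leq\frac12$, and $J(U_{-1},U_0)$ otherwise. So (a) follows from \eqref{rel}.

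Under the hypotheses of (b), the quantities $E(U_{k+q}|U_k)$, $E(V_{k+p}|U_k)$ and $E(V_k|U_k)$ tend to $0$ as $k\to+\infty$. By \eqref{rel}, $E(v|u)\to0$ means that $x,y\to1$ and $\zeta\to0$, and this relation is symmetric and transitive. As $p$ and $q$ are coprime,
$$E(U_{k+i}|U_k)\to0,\qquad E(V_{k+i}|U_k)\to0\qquad\text{for each fixed }i\in\Z.$$
By Lemma \ref{gas} (ii) and (iii), $\cF^\theta_k(U)$ then differs from the value of $\cF^\theta$ at the constant state $U_k$ by $o(a_k)$ in the norm $\|\cdot\|_{U_k}$. With $\sigma=\sigma(\theta)$ this means that
$$\|f(U_k)-\sigma U_k-f(u_-)+\sigma u_-\|_{U_k}=o(a_k).$$
Now \eqref{conv} and Lemma \ref{approx}, with $P_k^*=P_k$, give (b). Theorem \ref{main} applies, and the choice $h_k=0$ proves (i).

\textbf{Step III}: Let $\lambda=1/(q|s|)$, so that $p=-1$, and use \eqref{h}. Let $U$ be a solution of \eqref{P} with $\nu(U)=\delta$. We claim that its values lie in a compact subset of $K$ independent of $q$. From \eqref{total}, the equation and \eqref{r},
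\begin{gather}
\sum_kE(V_{k-1}|U_k)+\frac1q\sum_k\hat D_k\leq c,\label{u1}\\
\|V_k-U_k\|_{U_k}+\|V_{k-1}-U_k\|_{U_k}\leq cr_k/q.\label{u2}
\end{gather}
Divide $\Z$ into the \emph{blocks} $I=\{lq+1,\dots,(l+1)q\}$, and denote the mean over $I$ by $[\,\cdot\,]$. We prove two facts.

\emph{If $U$ lies in a compact set $C\subset K$ on one block, then on the next block $I$ it lies in a compact set depending only on $C$.} Here constants may depend on $C$. For $k\in I$, either $E_k^-\leq1$ and $a_k\leq c$, or $a_k\leq a_k^-\leq\hat D_k$. So $[r]\leq c$ by \eqref{r} and \eqref{u1}. For $u=U_k$ and $v\in\{V_{k-1},V_k\}$, the quantity $E(v|u)$ is bounded by \eqref{V} and \eqref{u1}. Hence $x^{\pm1}$, $y^{\pm1}$, $\zeta$ are bounded and
$$|\log x|+|\log y|+|\zeta|\leq c\|v-u\|_u.$$
In particular $V_{lq}$ lies in a compact set determined by $C$. Summing \eqref{u2} along the chain $V_{lq},U_{lq+1},V_{lq+1},\dots$ bounds first $\log\tau$ and $\log e$ on $I$, and then $w$.

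\emph{There are $\varepsilon>0$ and a compact $C_0\subset K$ such that $U$ lies in $C_0$ on every block with $[\hat D]\leq\varepsilon$.} Otherwise there is a sequence of integers $q$, solutions $U$, blocks $I$ and indices $i\in I$ along which $[\hat D]\to0$ and $U_i$ leaves every compact subset of $K$. Let $\bar g:=\max_Ig_k$. By \eqref{conv} and \eqref{r},
$$[gr]\leq c\big(\eta[M]+\bar g[\hat D]/\eta\big)\qquad(0<\eta\leq1).$$
By \eqref{u2}, \eqref{conv} and Lemma \ref{gas} (ii), the oscillations of $\tau$, $w$ and $\sqrt e$ over the states $U_k,V_k$, $k\in I$, are at most $c[gr]$. Taking $\eta=1$, we get $\bar g\leq c[M]+c\bar g[\hat D]$, so eventually $\bar g\leq c[M]$. Letting $\eta\to0$ slowly then gives $[gr]=o([M])$. In particular $1+\tau_i+[P]=(1+o(1))[M]$.

At the last index $k$ of $I$, the identity $\cF_k(U)=\cF(u_-)$ reads
$$[\hat F]-sV_k=f(u_-)-su_-.$$
We apply Lemma \ref{approx} to $U_i$, with $\sigma=s$ and $P^*=[P]$. By \eqref{conv}, \eqref{r} and the oscillation bound, $|z_1|+|z_2|\leq c[gr]=o([M])$. So $[M]$ is bounded, and with it $\bar g$ and $\max_I|w_k|$. Consequently $[gr]$ and the three oscillations tend to $0$. The same estimates now give $z_3\to0$, and
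$$P^*\tau_i-(\gamma-1)e_i=[P(\tau_i-\tau)]+(\gamma-1)[e-e_i]\to0.$$
Hence the states $U_i$ are relatively compact in $K$, a contradiction.

By \eqref{u1}, at most $c/\varepsilon$ blocks have $[\hat D]>\varepsilon$. Since $U_k\in B$ for $k\leq0$, the two facts prove the claim.

\textbf{Step IV}: By Step III, $n_k\leq c$. For large $q$ we thus have $h_k=\lambda$ for all $k$, which proves (ii). These profiles take values in a fixed compact convex subset of $K$, and $\cD_k\geq\beta\hat D_k/q$. Here $\hat D$ comes from the local map $D_j(u)=\sum_\pm a(u_j,u_{j\pm1})E(u_{j\pm1}|u_j)$, which vanishes identically only on constant sequences. Also $V_k=U_{k+1}=U_k+O(1/q)$. The passage to the limit $q\to\infty$ in the proof of Theorem \ref{semi} therefore applies, with $\beta$ in place of $1/\lambda_0$. It proves (iii).
\end{proof}

\end{document}
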